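# Cutoff and limit profile for the card-cyclic-to-random shuffle

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the card-cyclic-to-random shuffle, the card with label $t \bmod n$ is removed at time $t$ and reinserted at a uniform position. Morris, Ning and Peres proved that the mixing time has order $n\log n$ and asked whether there is cutoff. We prove cutoff at $0.23936\ldots\, n\log n$ with window $O(n)$. We also find the total variation distance up to $o(1)$ at all times, and show that the sorted deck is asymptotically a worst starting state.

## 1. Introduction

Let $d_x(t)$ be the total variation distance from the uniform law $U$ after $t$ steps, starting from the deck $x$. Put $d(t)=\max_x d_x(t)$ and $t_{\rm mix}(\varepsilon)=\min\{t:d(t)\le\varepsilon\}$. Let
$$\lambda=-a+ib,\qquad a=2.0888\ldots,\quad b\approx 7.4615,$$
be the root of $e^{-\lambda}=1-\lambda$ in the open upper half-plane with the largest real part.

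**Previous results.** Pinsky [7] introduced the shuffle and showed that $n$ steps do not mix it. Morris, Ning and Peres [6] proved
$$\Big(\frac1{2+2a}-o(1)\Big)n\log n\le t_{\rm mix}(\varepsilon)\le (6.586\ldots+o(1))\,n\log n,$$
where $1/(2+2a)=0.1618\ldots$. They posed cutoff as an open problem. Bernstein and Nestoridi [1] state the upper bound $\frac32 n\log n$, improving a bound of $4n\log n$ that they credit to Saloff-Coste and Zúñiga. To my knowledge, $0.1618\ldots$ and $3/2$ are the best constants in the literature.

**New results.** Let $\Phi$ be the standard normal distribution function, let $q(u)=1-e^{-\lambda u}$, and define
$$V_n(t)=2n\int_{t/n}^\infty\int_0^1\big(\operatorname{Re}[e^{\lambda x}q(u)]\big)^2\,\frac{du}{u}\,dx .$$
The inner integral is $e^{-2ax}$ times a continuous, strictly positive, periodic function. So $V_n$ is strictly decreasing and $V_n(t)\asymp ne^{-2at/n}$.

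**Theorem 1.** *As $n\to\infty$,*
$$\sup_{t\ge0}\Big|\,d(t)-\Big(2\Phi\big(\tfrac12\sqrt{V_n(t)}\big)-1\Big)\Big|\longrightarrow0 .$$
*The same holds with $d$ replaced by $d_{\rm id}$, the distance when starting from the sorted deck. In particular the shuffle has cutoff: for every $\varepsilon\in(0,1)$,*
$$t_{\rm mix}(\varepsilon)=\frac{n\log n}{2a}+O_\varepsilon(n),\qquad \frac1{2a}=0.23936\ldots$$

**Method and credit.** We encode the insertions by a random forest, whose depth-first exploration reveals the final deck from left to right. The main step, Proposition 6, computes the conditional law of each next card. It rests on an exact conservation law, (12), which holds for the random set of unexplored cards whatever its fluctuations. A martingale likelihood-ratio argument then gives the profile.

The insertion rule behind the forest is the "label coupling" of [6]. The moving-average equation, the root $\lambda$ and the coupling in Section 7 also come from [6]. The exploration is modelled on the contour process of splitting trees studied by Lambert [5].

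We use two standard martingale results.

* **Freedman's inequality** [3]. A martingale started at $0$, with increments bounded by $c$ and predictable quadratic variation at most $v$, reaches absolute value $x$ with probability at most $2\exp(-x^2/(2v+2cx/3))$.
* **Martingale central limit theorem** [4, Corollary 3.1]. Suppose a martingale difference array satisfies the conditional Lindeberg condition, and the sum of its conditional variances tends in probability to a constant $v$. Then its row sums converge in law to $N(0,v)$.

## 2. Notation and a reduction

Set
$$L=\log n,\qquad M=\lceil e^{\sqrt L}\rceil,\qquad \eta=M^{-1/3},\qquad K=n-M .$$
The notation $\tilde O$ hides a fixed power of $L$. Thus $\tilde O(\eta)=o(1)$, and $n^{-c}=O(\eta)$ for each $c>0$. We write $o_P(1)$ for a term tending to $0$ in probability.

We study the deck at a time
$$T=sn,\qquad s=\frac{L}{2a}+O(1).$$
Then $e^{-as}\asymp n^{-1/2}$ and $V:=V_n(T)\asymp1$. Implied constants may depend on the bound for $|s-L/2a|$, but not on the initial deck.

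Let $t_0=\lceil n/L\rceil$. Call a deck *spread* if any $\lceil L^3\rceil$ consecutive cards include one with label at least $n/2+1$. Call it *almost sorted* if deleting the $t_0$ largest labels leaves a sorted deck.

**Proposition 2.**

(a) *Uniformly over spread decks $x$, we have $d_x(T)\le2\Phi(\sqrt V/2)-1+o(1)$.*

(b) *There is a set $\Gamma$ of decks, depending only on $n$ and $T$, such that, uniformly over spread and almost sorted $x$,*
$$\mathbb P_x(\text{the deck at time }T\text{ lies in }\Gamma)-U(\Gamma)=2\Phi(\sqrt V/2)-1+o(1).$$

**Proof of Theorem 1 from Proposition 2.** Run $t_0$ steps from any deck. The cards with labels above $t_0$ keep their relative order. Fix $\lceil L^3\rceil$ of them that are consecutive in this order. The probability that no insertion falls between the first and the last of them is at most $(1-(L^3-1)/n)^{t_0}\le e^{-L^2/2}$.

Now shift the labels cyclically so that the next card to move has label $1$. The moved cards receive the $t_0$ largest labels. By a union bound, the deck is spread with probability $1-o(1)$. If we started from the sorted deck, it is also almost sorted.

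Since $V_n(T+t_0)=V_n(T)+o(1)$, Proposition 2 gives both profile statements uniformly on each window $|t-nL/2a|\le Cn$. Each step preserves $U$, so $d_x$ is nonincreasing. As $V_n(t)\asymp ne^{-2at/n}$, letting $C\to\infty$ extends the statements to all $t$. ∎

From now on the initial deck is a fixed spread deck.

**Names.** Treat each reinserted card as a new card, named by its insertion time. The initial card with label $\ell$ gets the name $\ell-n$. Step $t$ thus removes card $t-n$ and inserts card $t$. The *initial* cards are $1-n,\dots,0$, and the *final* cards form the set $F=\{T-n+1,\dots,T\}$.

For an initial card $j$, a set $A$ of initial cards, and a final card $i$, put
$$u_j=\frac{j+n-1}{n},\qquad r_j=2u_j,\qquad W(A)=\sum_{j\in A}r_j,\qquad \omega_i=\frac{T+1-i}{n}.$$
Because the deck is spread, each set $A$ of consecutive cards of the initial deck satisfies
$$W(A)\ge\big\lfloor |A|/\lceil L^3\rceil\big\rfloor. \tag{1}$$

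**A kernel.** For $u,\omega\in[0,1]$ define, by continuity when $u=0$,
$$f_u(\omega)=-\frac{\sqrt n}{u}\operatorname{Re}\big[\lambda^{-1}e^{\lambda s}q(u)q(\omega)\big].$$
This function and its first derivatives are bounded uniformly in $n$. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2([0,1],d\omega)$.

The equation $e^{-\lambda}=1-\lambda$ gives
$$\int_0^1q=0,\qquad\int_0^1q^2=-\frac\lambda2,\qquad\int_0^1|q|^2=\frac{|\lambda|^2}{2a}.$$
Hence, for any $z\in\mathbb C$,
$$\int_0^1\big(\operatorname{Re}[zq(\omega)/\lambda]\big)^2d\omega=\frac{|z|^2}{4a}-\operatorname{Re}\frac{z^2}{4\lambda}=\int_0^\infty\big(\operatorname{Re}[ze^{\lambda x}]\big)^2dx .$$
It follows that
$$\int_0^1f_u(\omega)\,d\omega=0,\qquad\int_0^12uf_u\,du=0,\qquad\int_0^12u\|f_u\|^2du=V. \tag{2}$$

## 3. A perturbed renewal equation

Let $\iota=\mathbf 1_{(0,1]}$ and $\rho=\sum_{k\ge1}\iota^{*k}$. We have $\rho(x)=e^x$ on $(0,1]$ and $\rho(x)=\int_{x-1}^x\rho$ for $x>1$. Therefore $1\le\rho\le e$ on $(0,\infty)$. Moreover, for some $a'>a$,
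$$\rho(x)=2+2\operatorname{Re}e^{\lambda x}+O(e^{-a'x}). \tag{3}$$

To see this, note that $\rho-\iota$ has Laplace transform $\hat\iota^{\,2}/(1-\hat\iota)$, where $\hat\iota(z)=(1-e^{-z})/z$. The pole at $0$ has residue $2$. The other poles are the nonzero roots of $e^{-z}=1-z$, and each has residue $1$. They have negative real part, since $|\hat\iota(z)|<1$ for $\operatorname{Re}z\ge0$, $z\ne0$.

A root $-\alpha+i\gamma$ satisfies $e^{2\alpha}=(1+\alpha)^2+\gamma^2$. So each vertical strip contains finitely many roots, and only $\lambda,\bar\lambda$ have real part $-a$. The transform is $O(|z|^{-2})$ at infinity in vertical strips. Shifting the inversion contour proves (3).

The *discrepancy* of nonnegative weights $w_1,\dots,w_T$ is
$$\max_I\Big|\sum_{t\in I}w_t-\frac{|I|}n\Big|,$$
where $I$ ranges over integer intervals. We call the weights *regular* if their discrepancy is $\tilde O(\eta)$.

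**Lemma 3.** *Let $w$ have discrepancy at most $\theta$, where $1/n\le\theta=o(1/L)$. Let $(\beta_t)_{t\ge1}$ vanish for $t>2n$ and have total variation $O(1)$. Suppose*
$$y_t=\beta_t+\sum_{\max(0,t-n)<i<t}w_iy_i\qquad(1\le t\le T).$$
*Put $Y(x)=y_{\lceil nx\rceil}$ and $B(x)=\beta_{\lceil nx\rceil}$ on $(0,s]$, and set both to $0$ for $x\le0$. Then:*

(a) *$Y=B+\rho*B+O(\theta L)$ on $(0,s]$. In particular $Y=O(1)$.*

(b) *There is a number $\kappa$ such that, for $x\in[s-1,s]$,*
$$Y(x)=\kappa+2\operatorname{Re}\Big[e^{\lambda x}\int_0^2e^{-\lambda z}B(z)\,dz\Big]+O\big(\theta L(|\kappa|+e^{-as})+e^{-a's}\big).$$

**Proof.** Put $\delta(x)=Y(x)-B(x)-\int_{x-1}^xY$. Summation by parts bounds $|\sum_{i\in I}(w_i-1/n)y_i|$ by $\theta$ times the sum of $\max_I|y|$ and the variation of $y$ on $I$. That variation is controlled by
$$y_{i+1}-y_i=\beta_{i+1}-\beta_i+w_iy_i-w_{i+1-n}y_{i+1-n},$$
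where terms with nonpositive index are zero. Any $n$ consecutive weights sum to at most $2$, so
$$|\delta(x)|\le C\theta\Big(\mathbf 1_{\{x\le3\}}+\sup_{[x-3,x]}|Y|\Big). \tag{4}$$

Solving the renewal equation $Y=B+\delta+\iota*Y$ gives
$$Y=(B+\delta)+\rho*(B+\delta).$$
Thus $\sup|Y|\le C+C\theta L(1+\sup|Y|)$. This gives $Y=O(1)$, and then (a).

For (b), let $\kappa=2\int_0^s(B+\delta)$ and define
$$\mathcal Tg(x)=g(x)-2\int_x^sg+\int_0^x(\rho(x-z)-2)g(z)\,dz .$$
Then $Y=\kappa+\mathcal TB+\mathcal T\delta$. Use the norm
$$\|g\|_*=\sup_{0<x\le s}\frac{|g(x)|}{|\kappa|+e^{-ax}} .$$
By (3), $\|\mathcal Tg\|_*\le CL\|g\|_*$ for every $g$. Also $\|\mathcal TB\|_*\le C$, because $B$ is bounded and supported in $(0,2]$. By (4), $\|\delta\|_*\le C\theta(1+\|Y\|_*)$.

Hence $\|Y\|_*=O(1)$ and $\|\mathcal T\delta\|_*=O(\theta L)$. Evaluating $\mathcal TB(x)$ for $x>2$ by (3) proves (b). ∎

## 4. The insertion forest

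Place a permanent marker $*$ at the left end of the deck. For $1\le t\le T$, choose independently a *parent* $\pi(t)$, uniform in the $n$-element set
$$C_t=\{*\}\cup\{t-n+1,\dots,t-1\}.$$
Insert card $t$ immediately to the right of its parent. This realizes the shuffle.

The parents define a forest whose roots are $*$ and the initial cards. Order the roots from left to right, and order the children of each vertex by decreasing name. By induction on $t$, the deck at each time lists its cards in the depth-first order (preorder) of this forest.

For a set $A$ of roots, let $D_A$ consist of $A$ and all its descendants. For any set $R$ of vertices put
$$Z_t(R)=|R\cap C_t|,\qquad w_t(R)=\frac{\mathbf 1_R(t)}{Z_t(R)}\qquad(1\le t\le T).$$
We use $w(R)$ only when all the denominators are positive.

**Lemma 4.** *There is an event $\mathcal E$, with $\mathbb P(\mathcal E^c)\le e^{-cL^2}$, on which the following hold.*

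(a) *For every set $A$ of consecutive cards of the initial deck, with $W=W(A)$,*
$$Z_t(D_A)\ge W/2-O\big(L^4\sqrt{1+W}\big)\qquad(1\le t\le T),$$
$$Z_t(D_A)=W\big(1+O(n^{-1/4})\big)+O\big(L^4\sqrt{1+W}\big)\qquad(T/2\le t\le T).$$

(b) *Every tree, including that of $*$, has $O(L^5)$ vertices.*

(c) *For every suffix $A$ of the initial deck with $W(A)\ge M/2$, the weights $w(D_A)$ are regular.*

**Proof.** Let $A$ be as in (a), or let $A=\{*\}$ and $W=0$. Write $Z_t=Z_t(D_A)$ and $\xi_t=\mathbf 1\{t\in D_A\}$. Reveal the parents in time order. Then $Z_t$ is predictable, the variables $\Delta_t=\xi_t-Z_t/n$ are martingale differences, and
$$Z_t=|A\cap C_t|+\sum_{\max(0,t-n)<i<t}\big(Z_i/n+\Delta_i\big). \tag{5}$$

*Means.* For a single initial card $j$ and $x=t/n$, Lemma 3(a) with $w\equiv1/n$ gives
$$\mathbb EZ_t(D_{\{j\}})=\mathbf 1_{\{x\le u_j\}}+\int_0^{\min(x,u_j)}\rho(x-z)\,dz+O(L/n).$$
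Summing over $j\in A$ gives $\mathbb EZ_t\ge W/2-O(L)$ for all $t$. By (3), it also gives $\mathbb EZ_t=W(1+O(n^{-1/4}))+O(L)$ for $t\ge T/2$.

Let $H_t=\mathbb EZ_t(D_{\{0\}})=O(1)$. For $A=\{*\}$, equation (5) gives $\mathbb EZ_t=1+n^{-1}\sum_{1\le i<t}H_{t-i}=O(L)$. In every case,
$$\mu:=\frac1n\sum_{t\le T}\mathbb EZ_t=O(LW+L^2).$$

*Fluctuations.* By the linearity of (5),
$$Z_t-\mathbb EZ_t=\sum_{1\le i<t}H_{t-i}\Delta_i .$$
Let $x_0=L^3\sqrt{1+\mu}$, so that $x_0=O(L^4\sqrt{1+W})$. Let $\tau$ be the first $t$ with $|Z_t-\mathbb EZ_t|>x_0$.

For fixed $t$, the martingale sum $\sum_{i<t}H_{t-i}\Delta_i\mathbf 1_{\{i<\tau\}}$ has bounded increments and predictable quadratic variation $O(\mu+Lx_0)$. It equals $Z_t-\mathbb EZ_t$ on $\{\tau=t\}$. Freedman's inequality gives $\mathbb P(\tau=t)\le2e^{-cL^2}$.

A union bound over $t$ and $A$ proves (a). It also shows that each tree has $O(L^4)$ vertices in each $C_t$. Since $O(L)$ such sets cover all vertices other than $T$, (b) follows.

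*Regularity.* For a suffix $A$ and an interval $I$, consider the martingale sum
$$\sum_{t\in I:\ Z_t\ge M/5}\Big(\frac{\xi_t}{Z_t}-\frac1n\Big).$$
Its increments are $O(1/M)$ and its predictable quadratic variation is $O(L/M)$. So its absolute value exceeds $\eta$ with probability at most $2e^{-cM^{1/3}/L}$. If $W(A)\ge M/2$, then (a) gives $Z_t\ge M/5$ for all $t$. A union bound over $A$ and $I$ proves (c). ∎

## 5. Exploring the forest

To *explore* a vertex $c$, ask "is $\pi(t)=c$?" for the following values of $t$, in decreasing order:

* $t=T,\dots,1$, if $c=*$;
* $t=\min(c+n-1,T),\dots,\max(c,1)$, otherwise.

After a positive answer, card $t$ is *discovered*, and we explore it completely before continuing with $c$. The question with $t=c$ always has a negative answer, and is included for convenience. We first explore $*$. We then discover and explore each initial card in turn, from left to right. Cards are thus discovered in depth-first order.

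Call $t$ the *level* of the question. The level evolves as follows.

* After a negative answer at level $t$, it becomes $t-1$.
* After a positive answer at level $t$, it becomes $\min(t+n-1,T)$.
* At level $0$, the next initial card $j$ is discovered and the level becomes $j+n-1$.

Suppose we ask whether $\pi(t)=c$, and let $R'$ be the set of cards not yet discovered. Given the past, the answer is positive with probability
$$\frac{\mathbf 1_{R'}(t)}{1+Z_t(R')}. \tag{6}$$
Indeed, if $t$ has already been discovered, its parent is not $c$. If $t\in R'$, then $\pi(t)$ is uniform on the candidates in $C_t$ that have not been excluded. Completely explored candidates have been excluded. So have the strict ancestors of $c$, whose questions have already descended to levels at most $c<t$. The remaining candidates are $c$ and the elements of $R'\cap C_t$.

Let $\sigma_1,\dots,\sigma_n$ be the final cards in order of discovery. This list is the deck at time $T$. *Stage $k$* begins just after the discovery of $\sigma_{k-1}$, or at the start if $k=1$. It ends with the discovery of $\sigma_k$. Every stage begins at level $T$.

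Let $\mathcal F_k$ be generated by the first $k$ stages, and write $\mathbb E_k=\mathbb E[\,\cdot\mid\mathcal F_k]$. We also use the following notation.

* $R_k$ is the set of cards undiscovered at the start of stage $k$.
* $A_k$ is the set of initial cards in $R_k$. It is a suffix of the initial deck.
* $F_k=F\cap R_k$, and $m_k=|F_k|=n-k+1$.
* $J_k$ is the set of initial cards discovered during stage $k$.

**Lemma 5.** *On $\mathcal E$, each stage discovers at most $N=\lceil L^{19}\rceil$ cards. Moreover, for $k\le K$, the weights $w(R_k)$ are regular and*
$$W(A_k)=m_k(1+\tilde O(\eta)),\qquad \min_tZ_t(R_k)\ge m_k/3,\qquad Z_t(R_k)=m_k(1+\tilde O(\eta))\ \text{ for }t\in F.$$

**Proof.** By (1), any $\lceil L^{13}\rceil$ consecutive initial cards have $W\ge L^{10}/2$. By Lemma 4(a) they have a final descendant. So a stage meets $O(L^{13})$ trees, and Lemma 4(b) gives the first claim.

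The set $R_k$ is the union of $D_{A_k}$ and part of one further tree. Hence $Z_t(R_k)=Z_t(D_{A_k})+O(L^5)$ and $m_k=Z_T(D_{A_k})+O(L^5)$. Since $m_k>M$, Lemma 4(a) gives the three displayed estimates. It follows that
$$\sum_t|w_t(R_k)-w_t(D_{A_k})|=\tilde O(1/m_k).$$
Regularity now follows from Lemma 4(c). ∎

Define
$$\mathcal G_k=\{\mathbb P(\mathcal E^c\mid\mathcal F_{k-1})\le n^{-10}\}\in\mathcal F_{k-1}.$$
By Markov's inequality, all the $\mathcal G_k$ hold simultaneously with probability $1-o(1)$. For $k\le K$, the conclusions of Lemma 5 about $R_k$ and $A_k$ hold on $\mathcal G_k$. This is because they are $\mathcal F_{k-1}$-measurable and $\mathcal E$ has positive conditional probability.

In particular, on $\mathcal G_k$ we have $w_i(R_k)=(1+\tilde O(\eta))/m_k$ for $i\in F_k$. Regularity and summation by parts then give
$$\frac1{m_k}\sum_{i\in F_k}g(\omega_i)=\int_0^1g+\tilde O(\eta) \tag{7}$$
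for every $g$ whose supremum norm and Lipschitz constant are $O(1)$.

We also need a law of large numbers. For deterministic numbers $c_{k,j}=O(1)$,
$$\frac1n\sum_{k\le K}\mathbb E_{k-1}\sum_{j\in J_k}c_{k,j}=\frac1n\sum_{k\le K}\sum_{j\in J_k}c_{k,j}+o_P(1). \tag{8}$$
Indeed, the difference is a martingale sum with variance $O(n^{-2}\sum_k\mathbb E|J_k|^2)=\tilde O(1/n)$.

## 6. The law of the next card

For a set $A$ of initial cards, put
$$\bar f_A=\frac1{W(A)}\sum_{j\in A}r_jf_{u_j},$$
with $\bar f_A=0$ if $W(A)=0$. Let $A(j)$ be the suffix of the initial deck that begins with $j$, and set
$$g_j=f_{u_j}-\bar f_{A(j)} .$$
These are deterministic functions of $\omega$. They are uniformly bounded and uniformly Lipschitz.

Define $\epsilon_k(i)$, for $i\in F_k$, and the function $\Psi_k$ by
$$\mathbb P(\sigma_k=i\mid\mathcal F_{k-1})=\frac{1+\epsilon_k(i)}{m_k},\qquad\Psi_k=\mathbb E_{k-1}\sum_{j\in J_k}r_jg_j .$$

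**Proposition 6.** *On $\mathcal G_k$, uniformly in $k\le K$ and $i\in F_k$,*
$$\mathbb E_{k-1}\sum_{j\in J_k}r_j=1+\tilde O(\eta), \tag{9}$$
$$\epsilon_k(i)=\frac{\Psi_k(\omega_i)}{\sqrt n}+\tilde O\Big(\frac\eta{\sqrt n}+\frac1{m_k}\Big). \tag{10}$$
*In particular, $\Psi_k$ is uniformly bounded and uniformly Lipschitz, and $\max_i|\epsilon_k(i)|=o(1)$.*

**Proof.** Condition on a history in $\mathcal G_k$. Write $R=R_k$, $A=A_k$, $m=m_k$ and $w_t=w_t(R)$. These weights stay fixed throughout the stage.

Let $\varphi$ be one of the two test functions
$$\varphi=\mathbf 1_F\qquad\text{or}\qquad\varphi=m\mathbf 1_{\{i\}}-\mathbf 1_F .$$
Define $v_T,v_{T-1},\dots,v_{1-n}$ by the backward recursion
$$v_t=\varphi(t)+\sum_{\substack{t<\ell<t+n\\1\le\ell\le T}}w_\ell v_\ell . \tag{11}$$

**Step 1: conservation.** Sum (11) over $t\in R$. The term $w_\ell v_\ell$ occurs $Z_\ell(R)$ times, and $w_\ell Z_\ell(R)=\mathbf 1_R(\ell)$. So all the $v_\ell$ with $\ell\ge1$ cancel, leaving the exact identity
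$$\sum_{j\in A}v_j=\sum_{t\in F_k}\varphi(t). \tag{12}$$

**Step 2: the values at initial cards.** For an initial card $j$, (11) reads $v_j=\sum_{t=1}^{nu_j}w_tv_t$. We estimate these $v_t$ by applying Lemma 3 in reversed time, with $\theta=\tilde O(\eta)$.

For $\varphi=\mathbf 1_F$, take $y_{T+1-t}=v_t$. Then $B=\iota$ and $B+\rho*B=\rho$. So $v_t=O(1)$ for $1\le t\le T$, and $v_t=2+\tilde O(\eta)$ for $1\le t\le n$. Hence, for each initial card $j$,
$$v_j=r_j+\tilde O(\eta). \tag{13}$$

For $\varphi=m\mathbf 1_{\{i\}}-\mathbf 1_F$, take $y_{T+1-t}=v_t-m\mathbf 1_{\{t=i\}}$. Writing $\omega=\omega_i$, we get
$$B=mw_i\mathbf 1_{(\omega,\,\omega+1-1/n]}-\mathbf 1_{(0,1]},\qquad mw_i=1+\tilde O(\eta).$$
Lemma 3(a) gives $v_t=m\mathbf 1_{\{t=i\}}+O(1)$. Since $\int_0^1e^{-\lambda z}dz=1$, we have
$$\int_0^2 e^{-\lambda z}B(z)\,dz=-q(\omega)+\tilde O(\eta).$$
By Lemma 3(b), for $1\le t\le n$,
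$$v_t=\kappa-2\operatorname{Re}\big[q(\omega)e^{\lambda(s-t/n)}\big]+\tilde O(\eta)\big(|\kappa|+n^{-1/2}\big).$$
Sum this against the regular weights $w_t$, using $\int_0^ue^{-\lambda z}dz=q(u)/\lambda$. With $\kappa'=\sqrt n\,\kappa/2$, the result is
$$\sqrt n\,v_j=r_j\big(\kappa'+f_{u_j}(\omega)\big)+\tilde O(\eta)(|\kappa'|+1).$$

For this $\varphi$ the right side of (12) is zero. Also $|A|=\tilde O(W(A))$ by (1). Summing over $j\in A$ and dividing by $W(A)$ therefore gives
$$\kappa'+\bar f_A(\omega)=\tilde O(\eta)(|\kappa'|+1).$$
Thus $\kappa'=-\bar f_A(\omega)+\tilde O(\eta)$, and
$$\sqrt n\,v_j=r_j\big(f_{u_j}(\omega_i)-\bar f_A(\omega_i)\big)+\tilde O(\eta). \tag{14}$$

**Step 3: an approximate martingale.** For either test function, we claim that
$$\mathbb E_{k-1}\varphi(\sigma_k)=\mathbb E_{k-1}\sum_{j\in J_k}v_j+\tilde O(1/m). \tag{15}$$

Put $h(t)=-\sum_{t<\ell\le T}w_\ell v_\ell$ for $0\le t\le T$. Consider the process that equals $h(\text{current level})$ during the stage, and jumps to $\varphi(\sigma_k)$ when the stage ends. It starts at $h(T)=0$. By (11), its increments are:

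* $-w_tv_t$, after a negative answer at level $t$;
* $v_t$, after a positive answer at level $t$, whether or not $t\in F$;
* $v_j$, when the initial card $j$ is discovered.

A question at level $t$ would have zero drift if its success probability were
$$p_t=\frac{w_t}{1+w_t}=\frac{\mathbf 1_R(t)}{1+Z_t(R)} .$$
Its true success probability $p'$ is given by (6), so its drift is $(p'-p_t)(1+w_t)v_t$. Let $\mathcal D$ be the sum of these drifts over the stage. The number of questions is deterministically $O(nT)$, so optional stopping gives (15) with error exactly $\mathbb E_{k-1}\mathcal D$.

On $\mathcal E$ the stage discovers at most $N$ cards. The level decreases between discoveries, so each level is visited at most $N+1$ times. There are three kinds of question.

1. If $t\notin R$, then $p'=p_t=0$.
2. If $t\in R$ is still undiscovered, then $0\le Z_t(R)-Z_t(R')\le N$ and $Z_t(R)\ge m/3$. So $|p'-p_t|=O(Nw_t/m)$. By Step 2, $\sum_tw_t|v_t|=O(L)$. These questions contribute $O(N^2L/m)$.
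3. If $t$ was discovered earlier in this stage, then $t\notin F$, so $v_t=O(1)$. Also $|p'-p_t|=p_t=O(1/m)$. There are at most $N$ such levels, and they contribute $O(N^2/m)$.

Thus $\mathcal D=\tilde O(1/m)$ on $\mathcal E$. We always have $|\mathcal D|=O(n^4)$, and $\mathcal E^c$ has conditional probability at most $n^{-10}$. This proves (15).

**Step 4: conclusion.** We have $\mathbb E_{k-1}|J_k|=\tilde O(1)$. So (13) and (15) give (9).

For the second test function, $\mathbb E_{k-1}\varphi(\sigma_k)=\epsilon_k(i)$. On $\mathcal E$, for each $j\in J_k$, the suffixes $A(j)$ and $A$ differ by at most $N$ cards. Since $W(A)\sim m$, this gives $\bar f_{A(j)}-\bar f_A=O(N/m)$ uniformly in $\omega$. The contribution of $\mathcal E^c$ is again negligible, so (14) and (15) give (10). ∎

## 7. The last $M$ cards

Proposition 6 covers the first $K=n-M$ positions. Since $M=n^{o(1)}$, any exponential contraction rate suffices for the remaining ones. We adapt the three-phase coupling of [6] to a packet of cards.

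**Lemma 7.** *The law of the final deck is within $o(1)$, in total variation, of a law invariant under permutations of the last $M$ positions.*

**Proof.** Reversing left and right preserves both the shuffle and the property of being spread. So it suffices to prove the statement for the first $M$ positions.

Choose a prefix $A$ of the initial deck with $2M\le W(A)\le2M+2$, and let $D=D_{A\cup\{*\}}$. At each time, the cards of $D$ then present form a prefix of the deck, which we call the *packet*. By Lemma 4, with probability $1-o(1)$,
$$Z_t(D)=(2+o(1))M\qquad\text{for all }T/2\le t\le T.$$
Condition on a value of $D$ with this property, and on nothing else.

The conditioning says only that $\pi(t)\in D$ if and only if $t\in D$. So the parents remain independent. The packet evolves independently of the rest of the deck, with a deterministic schedule of removals and insertions. An insertion at time $t$ is uniform among the $Z_t(D)$ gaps of the packet. In particular, a uniformly ordered packet stays uniformly ordered.

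Consider a round of $n$ consecutive steps after time $T/2$. Every card present at its start is removed during it, and no card inserted during it is removed. The packet receives at most $(2+o(1))M$ insertions. So the sum of $1/Z_t(D)$ over these insertions is at most $1+o(1)$.

Take two orders of the packet that differ by transposing adjacent cards $i<j$. We couple them in three phases, separated by the removals of $i$ and $j$. Let $x,y,z$ be the sums of $1/Z_t(D)$ over the insertions in the three phases.

In the first phase, insert at the same position in both packets. They then have the forms $\mathsf X\,i\,\mathsf A\,j\,\mathsf Y$ and $\mathsf X\,j\,\mathsf A\,i\,\mathsf Y$. Each insertion multiplies $\mathbb E(|\mathsf A|+1)$ by $1+1/Z_t(D)$. So at the end of this phase $\mathbb E|\mathsf A|=e^x-1+o(1)$.

After $i$ is removed, the packets are $\mathsf{XABY}$ and $\mathsf{XBAY}$, with $\mathsf B=(j)$. From then on, use the same parent in both packets, which preserves these forms. Each insertion multiplies $\mathbb E|\mathsf A|$ by $1+1/Z_t(D)$, and multiplies $\mathbb E|\mathsf A||\mathsf B|$ by $1+2/Z_t(D)$. The only card removed from $\mathsf A$ or $\mathsf B$ during the round is $j$. At the end of the round, therefore,
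$$\begin{aligned}\mathbb E|\mathsf A||\mathsf B|&=(e^x-1)(e^{2y}-e^y)e^{2z}+o(1)\\&=e^{2(x+y+z)}(1-e^{-x})(e^{-x}-e^{-x-y})+o(1)\\&\le\Big(\frac{e-1}2\Big)^2+o(1)<\frac34 .\end{aligned}$$

The two packets now differ by at most $|\mathsf A||\mathsf B|$ adjacent transpositions. By the triangle inequality (path coupling [2]), each round contracts the corresponding transportation distance by a factor $3/4$. The diameter is $O(M^2)$, and there are at least $s/2-2$ rounds.

So, given $D$, the final order of the packet is within $O(M^2(3/4)^{s/2})=o(1)$ of uniform. It is conditionally independent of the rest of the deck, and the packet has at least $M$ cards. ∎

## 8. The upper bound

We prove Proposition 2(a). Here and in Section 9, it suffices to treat an arbitrary sequence of admissible initial decks. Passing to a subsequence, we may assume $V\to V_\infty\in(0,\infty)$.

**The total bias.** Put
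$$\chi_k=\mathbf 1_{\mathcal G_k}\frac1{m_k}\sum_{i\in F_k}\epsilon_k(i)^2 .$$
We claim that
$$\sum_{k\le K}\chi_k\le V+o_P(1). \tag{16}$$

For a set $A$ of initial cards, let $Q(A)=\min_g\sum_{j\in A}r_j\|f_{u_j}-g\|^2$. The minimum is attained at $g=\bar f_A$. Hence
$$Q(A(j))\ge r_j\|g_j\|^2+Q(A(j)\setminus\{j\}).$$
Telescoping along the deck and using (2) gives
$$\frac1n\sum_jr_j\|g_j\|^2\le\frac1n\sum_jr_j\|f_{u_j}\|^2=V+o(1).$$

By Cauchy–Schwarz and (9), on $\mathcal G_k$ we have
$$\|\Psi_k\|^2\le(1+o(1))\,\mathbb E_{k-1}\sum_{j\in J_k}r_j\|g_j\|^2 .$$
The sets $J_k$ are disjoint, so (8) yields $n^{-1}\sum_{k\le K}\|\Psi_k\|^2\le V+o_P(1)$.

The squares of the error terms in (10) sum over $k\le K$ to $\tilde O(\eta^2+1/M)=o(1)$. Now (16) follows from (10), Minkowski's inequality, and (7) applied to $\Psi_k^2$.

**The likelihood ratio.** Let
$$\Lambda=\sum_{k\le K}\log\big(1+\epsilon_k(\sigma_k)\big).$$
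For any distinct final cards $i_1,\dots,i_K$, successive conditioning gives
$$\mathbb E\big[e^{-\Lambda};\ \sigma_1=i_1,\dots,\sigma_K=i_K\big]\le\prod_{k\le K}\frac1{m_k}.$$
The right side is the probability of this list under $U$. So for any set $\Gamma$ of decks determined by the first $K$ positions,
$$\mathbb P(\sigma\in\Gamma)-U(\Gamma)\le\mathbb E\big[1-e^{-\Lambda};\ \sigma\in\Gamma\big].$$
By Lemma 7, $d_x(T)$ equals the total variation distance for the first $K$ positions, up to $o(1)$. Therefore
$$d_x(T)\le\mathbb E(1-e^{-\Lambda})_++o(1). \tag{17}$$

With probability $1-o(1)$ we have $\Lambda=\sum_{k\le K}\ell_k$, where $\ell_k=\mathbf 1_{\mathcal G_k}\log(1+\epsilon_k(\sigma_k))$. By Proposition 6, the $\ell_k$ are uniformly $o(1)$. Since $\sum_{i\in F_k}\epsilon_k(i)=0$, Taylor expansion gives
$$\mathbb E_{k-1}\ell_k=(\tfrac12+o(1))\chi_k,\qquad\operatorname{Var}(\ell_k\mid\mathcal F_{k-1})=(1+o(1))\chi_k .$$

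We now pad the variance up to $V$. Let $\Delta=(V-\sum_k\chi_k)_+$. Given $\mathcal F_K$, let $\Lambda'$ be a sum of $n$ independent $N(\Delta/2n,\Delta/n)$ variables. By (16), $\sum_k\chi_k+\Delta\to V_\infty$ in probability. The martingale central limit theorem gives
$$\Lambda+\Lambda'\Rightarrow N(V_\infty/2,\,V_\infty).$$
Since $\mathbb E[e^{-\Lambda'}\mid\mathcal F_K]=1$, Jensen's inequality gives
$$\mathbb E(1-e^{-\Lambda})_+\le\mathbb E(1-e^{-\Lambda-\Lambda'})_+\longrightarrow\Phi(\sqrt{V_\infty}/2)-\Phi(-\sqrt{V_\infty}/2).$$
Together with (17), this proves Proposition 2(a). ∎

## 9. The lower bound

We prove Proposition 2(b). Assume that the initial deck is also almost sorted.

**The statistic.** For $0\le y<1$ define
$$\gamma_y=\frac1{1-y}\int_y^1f_{\sqrt z}\,dz,\qquad\psi_y=f_{\sqrt y}-\gamma_y,$$
and put $\psi_1=0$. Uniformly in $n$, the functions $\psi_y(\omega)$ are bounded, Lipschitz in $\omega$, and uniformly continuous in $y$.

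By (2), $\int_0^1\psi_y(\omega)\,d\omega=0$ and $\gamma_0=0$. Differentiation gives
$$\frac d{dy}\big[(1-y)\|\gamma_y\|^2\big]=\|\psi_y\|^2-\|f_{\sqrt y}\|^2 .$$
Integrating and using (2) again,
$$\int_0^1\|\psi_y\|^2dy=V. \tag{18}$$

For an ordering $\sigma$ of $F$, with $F_k=\{\sigma_k,\dots,\sigma_n\}$ as before, define
$$S=\sum_{k\le K}X_k,\qquad X_k=\frac1{\sqrt n}\Big(\psi_{k/n}(\omega_{\sigma_k})-\frac1{m_k}\sum_{i\in F_k}\psi_{k/n}(\omega_i)\Big).$$
Let $\Gamma=\{S>V/2\}$. This set depends only on $n$ and $T$.

**Under the uniform law.** The $X_k$ are martingale differences of size $O(n^{-1/2})$. Each $F_k$ is a uniform subset of $F$ of size greater than $M$. So the averages of $\psi_{k/n}$ and $\psi_{k/n}^2$ over $F_k$ differ from their integrals by $O(M^{-1/2})$ in $L^1$.

By (18), the conditional variances sum to $V+o_P(1)$. Hence $S\Rightarrow N(0,V_\infty)$, and
$$U(\Gamma)\to\Phi(-\sqrt{V_\infty}/2).$$

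**Under the shuffle.** By (7), (10) and (18),
$$\sum_{k\le K}\operatorname{Var}(X_k\mid\mathcal F_{k-1})=V+o_P(1).$$
The conditional means are
$$\mathbb E_{k-1}X_k=\frac1{\sqrt n\,m_k}\sum_{i\in F_k}\epsilon_k(i)\psi_{k/n}(\omega_i).$$
Using (10), (7) and then (8), we obtain
$$\sum_{k\le K}\mathbb E_{k-1}X_k=\frac1n\sum_{k\le K}\langle\Psi_k,\psi_{k/n}\rangle+o_P(1)=\frac1n\sum_{k\le K}\sum_{j\in J_k}r_j\langle g_j,\psi_{k/n}\rangle+o_P(1). \tag{19}$$

Let $nx_j$ be the position of $j$ in the initial deck. Since the deck is almost sorted, $u_j=x_j+O(1/L)$ for all but $t_0=o(n)$ cards. Riemann sums then give, uniformly in $j$,
$$\frac{W(A(j))}n=1-x_j^2+o(1),\qquad\frac1n\sum_{\ell\in A(j)}r_\ell f_{u_\ell}=\int_{x_j^2}^1f_{\sqrt z}\,dz+o(1).$$
Thus $\bar f_{A(j)}=\gamma_{x_j^2}+o(1)$, uniformly for $x_j$ bounded away from $1$. All the functions involved are bounded, so
$$\frac1n\sum_j\|g_j-\psi_{x_j^2}\|=o(1).$$

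On $\mathcal E$, Lemma 5 shows that for $k\le K$ and $j\in J_k$,
$$\frac kn=1-\frac{W(A(j))}n+o(1)=x_j^2+o(1).$$
It also shows that the initial cards outside $J_1\cup\dots\cup J_K$ have total weight at most $W(A_K)=O(M)$. The right side of (19) is therefore
$$\int_0^12x\|\psi_{x^2}\|^2dx+o_P(1)=V+o_P(1).$$

The martingale central limit theorem now gives $S\Rightarrow N(V_\infty,V_\infty)$. So $\mathbb P(\sigma\in\Gamma)\to\Phi(\sqrt{V_\infty}/2)$, and
$$\mathbb P(\sigma\in\Gamma)-U(\Gamma)\longrightarrow2\Phi(\sqrt{V_\infty}/2)-1 .$$
This proves Proposition 2(b) and completes the proof of Theorem 1. ∎
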